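\documentclass[11pt, reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\W{\mathbf{W}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\lr{\leftrightarrow}
\def\nlr{\nleftrightarrow}
\DeclareMathOperator{\Cov}{Cov}

\title{Factors of i.i.d.\ and the discontinuity of the random-cluster transition on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The wired random-cluster model on a nonamenable transitive graph is expected to percolate at its critical point whenever $q>2$. On every nonamenable unimodular transitive graph, we prove this for all $q$ in some interval $(2,q_0)$. Hutchcroft showed that the transition is continuous at $q=2$, so the order of the transition changes exactly at the Ising point. For graphs of small spectral radius we treat all $q>2$. In particular, every finitely generated nonamenable group has a Cayley graph on which all Potts models with at least three states have a discontinuous transition. The proof studies an Ising model living on a random subgraph, and relies on the fact that the random-cluster model is a monotone factor of i.i.d.
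\end{abstract}

\section{Introduction}

One reason to ask whether a model of statistical physics is a factor of i.i.d.\ is that, on a nonamenable graph, such processes inherit the spectral gap of the graph. Hutchcroft~\cite{Hut} used spectral bounds of this kind to prove that the Ising transition is continuous on all nonamenable unimodular transitive graphs. His questions led Angel, Ray and Spinka~\cite{ARS} to construct the Loop $O(1)$ model as a factor of i.i.d. The Ising model is the case $q=2$ of the random-cluster model, and it is believed to be the last continuous case: for $q>2$ the transition should be discontinuous on every nonamenable transitive graph (see \cite[Section 1.2]{Hut}). In this article we use factors of i.i.d.\ to prove discontinuity.

Throughout, $G=(V,E)$ is a connected, simple, transitive, unimodular graph of finite degree $d$, with a fixed vertex $o$. Cayley graphs are the main examples. We write $A$ for the adjacency matrix and $P=A/d$. The \textbf{spectral radius} $\rho$ is the norm of $P$ on $\ell^2(V)$. We always assume that $G$ is \textbf{nonamenable}, that is, $\rho<1$.

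A configuration is an element $\omega\in\{0,1\}^{E\cup V}$, and its clusters are the components spanned by its open edges. Fix $q\ge1$ and $\beta,h\ge0$. For finite $\Lambda\subset V$, declare open all sites outside $\Lambda$ and all edges disjoint from $\Lambda$, and sample the other coordinates from
\[
\phi_\Lambda(\omega)\propto (e^{2\beta}-1)^{\#\{\text{open edges meeting }\Lambda\}}\,(e^{2h}-1)^{\#\{\text{open sites in }\Lambda\}}\,q^{k(\omega)},
\]
where $k(\omega)$ counts the clusters with no open site. The limit $\phi$ as $\Lambda\uparrow V$ is the \textbf{wired random-cluster measure}. Let $I$ be the set of vertices whose cluster is infinite or contains an open site, and put
\[
\theta_q(\beta,h)=\phi(o\in I),\qquad \theta_q(\beta)=\theta_q(\beta,0),\qquad \beta_c(q)=\inf\{\beta:\theta_q(\beta)>0\}.
\]
For integer $q\ge2$, $\theta_q(\beta)$ is the spontaneous magnetization of the $q$-state Potts model. The transition is \textbf{discontinuous} if $\theta_q(\beta_c(q))>0$. Hutchcroft's theorem says that $\theta_2(\beta_c(2))=0$.

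Our main result needs no further assumption on the graph.

\begin{thm}\label{thm:main}
Let $G$ be a nonamenable unimodular transitive graph. There exist $q_0>2$ and $c>0$ such that
\[
\theta_q(\beta_c(q))\ge c\,(q-2)^2\qquad\text{for all }q\in(2,q_0).
\]
\end{thm}

The constant $q_0$ depends on $G$, and we do not prove the full conjecture, which asks for discontinuity for all $q>2$ on every such graph. We do obtain the whole range when the spectral radius is small.

\begin{thm}\label{thm:allq}
Let $G$ be a nonamenable unimodular transitive graph with $\rho\le 1/(800\log^2 d)$. Then $\theta_q(\beta_c(q))>0$ for every real $q>2$.
\end{thm}

\begin{corollary}\label{cor:groups}
Every finitely generated nonamenable group has a Cayley graph on which the wired random-cluster transition is discontinuous for all $q>2$ simultaneously. On this graph the spontaneous magnetization of the Potts model jumps at the critical point for every integer $q\ge3$.
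\end{corollary}

The threshold $q=2$ is known from exact computations on the complete graph~\cite{BGJ} and on regular trees~\cite{Hag}. On $\Z^2$ the threshold is $q=4$ \cite{DST,DGHMT}. On higher-dimensional lattices, discontinuity was proved for large $q$ by contour methods~\cite{LMMRS}, and for integer $q\ge3$ in high dimension by reflection positivity~\cite{BC}. Wu and Yang~\cite{WY} recently proved continuity on these lattices for $1<q<2$. On nonamenable graphs, H\"aggstr\"om, Jonasson and Lyons~\cite{HJL2} showed that the \emph{free} measure does not percolate at its critical point. Further results for large $q$, or for planar or highly nonamenable graphs, appear in \cite{Jon,HJL2,Sch}. To our knowledge, no published argument treats $q$ close to $2$ on a general nonamenable graph. The difficulty is that the jump vanishes as $q\downarrow2$, so it cannot be detected by a comparison with mean-field theory that has a fixed error.

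Let us describe the proof. Work with a small field $h>0$, and suppose that $\theta=\theta_q(\beta,h)$ is small. Color $I$ red, and color every other cluster red with probability $2/q$. Given the red set, we see an Ising model on it. Let $\bar\chi$ be the average truncated susceptibility of this Ising model, and let $\bar u$ be the expected size of the cluster of $o$ on the event that it is red and not in $I$. We prove that
\begin{equation}\label{eq:three}
\bar\chi\le \frac{2(q-1)}{q-2}\,\bar u,\qquad \bar\chi\ge c\,\theta\,\bar u^2,\qquad \theta\le C(h+\theta^3)\,\bar\chi .
\end{equation}
The first two inequalities say that $\bar\chi$ is at most of order $\theta^{-1}$. For small $h$, the third says that it is at least of order $\theta^{-2}$. Hence $\theta$ cannot be small and positive.

The first inequality is where $q>2$ enters. Its proof uses that $\phi$ is a \emph{monotone} factor of i.i.d. The other two use the spectral bound for factors of i.i.d.\ to control the fluctuations caused by the random red set. This in turn requires an estimate on the ordinary Ising model on $G$, which we establish up to and slightly beyond its critical point.

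\paragraph{Organization.}
Section~\ref{sec:back} collects background on factors and on the Ising model, and sets up the coloring. The first inequality in \eqref{eq:three} is proved in Section~\ref{sec:sum}, and the other two in Section~\ref{sec:gap}. Section~\ref{sec:ising} contains the Ising estimate. The main results are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:open} lists what remains open.

\section{Background}\label{sec:back}

\subsection{Coding definitions}

A process $(f_x)_{x\in V}$ is a \textbf{factor of i.i.d.}\ if it is a measurable, automorphism-equivariant function of i.i.d.\ variables on $V$. Allowing variables on $E\cup V$ gives the same notion \cite[Section 2.1]{ARS}. Unimodularity is used through the \textbf{mass transport principle}: $\sum_xF(o,x)=\sum_xF(x,o)$ for every invariant $F$ that is nonnegative or absolutely summable.

By a \textbf{kernel} we mean an invariant function $K:V^2\to[0,\infty)$ with finite row sum $\|K\|_1$. Its norm $\|K\|$ on $\ell^2(V)$ is at most $\|K\|_1$. Inequalities between matrices are entrywise. We write $B_r(x)$ for the ball of radius $r$ around $x$. Every finite $U\subset V$ has at least $\iota|U|$ boundary edges, where $\iota=(1-\rho)d$.

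A square-integrable function $f$ of countably many independent variables $(\xi_j)$ has an orthogonal (Hoeffding) decomposition $f=\sum_Tf_T$ over finite sets $T$ of indices. Given any linear order on the indices, $D_jf=\E[f\mid\xi_{\le j}]-\E[f\mid \xi_{<j}]$ is the sum of the $f_T$ with $\max T=j$. Therefore
\begin{equation}\label{eq:hoeff}
\Cov(f,g)=\sum_j\E[D_jf\,D_jg].
\end{equation}
The first part of the next lemma is standard (see \cite{LN,Hut}).

\begin{lemma}\label{lem:spec}
Let $f$ be a bounded factor of i.i.d.\ and let $K$ be a kernel.
\begin{enumerate}
\item[a.] If $\E f_o=0$, then $\|(Kf)_o\|_{L^2}\le\|K\|\,\|f_o\|_{L^2}$.
\item[b.] If $\|K\|_1\|K\|\le\frac18$ and $0\le f\le b+Kf$ for a constant $b$, then $\|f_o\|_{L^4}\le2(b+\|K\|_1\E f_o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each finite nonempty $T\subset V$, let $x$ spread the mass $\E(\sum_yK(x,y)f_{y,T})^2$ evenly over $T$. Two applications of mass transport give
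\[
\E(Kf)_o^2=\sum_{T\ni o}\frac1{|T|}\E\sum_x\Big(\sum_yK(x,y)f_{y,T}\Big)^2\le\|K\|^2\sum_{T\ni o}\frac1{|T|}\sum_y\E f_{y,T}^2=\|K\|^2\,\E f_o^2 .
\]
For part b, identify a factor $f$ with $f_o$, which is an arbitrary function measurable with respect to the events invariant under the stabilizer of $o$. The map $f\mapsto K(f-\E f_o)$ has norm at most $\|K\|$ on $L^2$ and at most $2\|K\|_1$ on $L^\infty$. By the Riesz--Thorin theorem its norm on $L^4$ is at most $\frac12$. So $\|f_o\|_{L^4}\le b+\|K\|_1\E f_o+\frac12\|f_o\|_{L^4}$.
\end{proof}

\subsection{The random-cluster model as a monotone factor}\label{sec:coding}

We refer to \cite{Gri} for positive association, the comparison inequalities, insertion tolerance and the Edwards--Sokal coupling. We need the following version of the construction in \cite{HJL1}.

Take independent uniform variables $L_s$ and $\xi_{k,s}$, for $s\in E\cup V$ and $k\ge1$. Start from the all-open configuration and perform sweeps $k=n,n-1,\dots,1$ of the heat-bath dynamics for $\phi_\Lambda$. Each sweep visits the coordinates in increasing order of $L$. It opens $s$ if $1-\xi_{k,s}$ is less than the conditional probability that $s$ is open, and closes $s$ otherwise. As $n\to\infty$ the output decreases to a configuration $\omega^\Lambda$, whose law given $L$ is $\phi_\Lambda$. It is decreasing in $\Lambda$ and increasing in $\xi$. Thus
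\[
\omega=\inf_\Lambda\omega^\Lambda
\]
is a factor of i.i.d., is increasing in $\xi$, and has law $\phi$ conditionally on $L$.

Each cluster of $\omega$ outside $I$ is determined by finitely many coordinates, so $I(\omega^\Lambda)\downarrow I(\omega)$. Hence $\theta_q(\beta,h)$ is an infimum of continuous increasing functions. In particular it is jointly right-continuous in $(\beta,h)$.

\subsection{The Ising model}

For finite $H\subset V$, consider the Ising measure with weight $\exp(\beta\sum_{xy\in E(H)}\sigma_x\sigma_y+h\sum_{x\in H}\sigma_x)$. Let $m^H_x$ be the mean of $\sigma_x$ and let $\Gamma_H(x,y)=\Cov(\sigma_x,\sigma_y)$. When $h=0$ we write $S_H$ for $\Gamma_H$. These quantities are set to zero outside $H$. Let $S_\beta=\lim_{H\uparrow V}S_H$. By sharpness \cite{ABF,DT}, $\|S_\beta\|_1<\infty$ for $\beta<\beta_c(2)$.

Besides the FKG and Griffiths inequalities, we use the following facts about finite ferromagnets with couplings $J_{xy}\ge0$.
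\begin{itemize}
\item \emph{GHS inequality.} In nonnegative fields, all third joint cumulants of the spins are nonpositive. In particular $\Cov(\sigma_y,\sigma_v\sigma_z)\le\Cov(\sigma_y,\sigma_v)\langle\sigma_z\rangle+\Cov(\sigma_y,\sigma_z)\langle\sigma_v\rangle$.
\item \emph{Ding--Song--Sun inequality} \cite{DSS}. In fields of arbitrary signs, $\Cov(\sigma_x,\sigma_y)$ is at most the zero-field value of $\langle\sigma_x\sigma_y\rangle$.
\item \emph{Modified Simon inequality} \cite{DT}. In zero field, if $o\in U$ and $z\notin U$, then $\langle\sigma_o\sigma_z\rangle\le\sum_{x\in U,y\notin U}\langle\sigma_o\sigma_x\rangle_U\,J_{xy}\,\langle\sigma_y\sigma_z\rangle$.
\end{itemize}

We also use random currents (see \cite{DC}). A current $n$ assigns a nonnegative integer to each edge. Its weight is $w(n)=\prod_eJ_e^{n(e)}/n(e)!$, and $\partial n$ is its set of vertices of odd degree. A field is represented by edges of coupling $h$ to a ghost vertex $g$. With $Z=\sum_{\partial n=\emptyset}w(n)$, put
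\[
\W^{x_1\dots x_l}[F]=Z^{-2}\sum_{\partial n_1=\{x_1\}\triangle\cdots\triangle\{x_l\}}\ \sum_{\partial n_2=\emptyset}w(n_1)w(n_2)F(n_1,n_2).
\]
Connections under $\W$ refer to the support of $n_1+n_2$. The switching lemma states that
\begin{equation}\label{eq:switch}
\W^{x_1\dots x_l}[x\lr y]=\langle\sigma_{x_1}\cdots\sigma_{x_l}\sigma_x\sigma_y\rangle\langle\sigma_x\sigma_y\rangle .
\end{equation}

\begin{lemma}\label{lem:field}
Let $h>0$ and $x\in R\subset V$. The free and plus Ising measures on the graph induced by $R$ coincide. Moreover, the sums $\sum_y\Gamma_{R\cap B_n(x)}(x,y)$ are at most $1/h$ and converge uniformly in $n$.
\end{lemma}

\begin{proof}
Let $m^{(r)}=m_x^{R\cap B_r(x)}$, which is increasing in $r$. By GHS, the magnetization is concave along nonnegative directions of the field. Switching off the field everywhere gives the bound $1/h$. Switching it off outside $B_r(x)$ gives
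\[
h\sum_{y\notin B_r(x)}\Gamma_{R\cap B_n(x)}(x,y)\le m^{(n)}-m^{(r)}\qquad(n\ge r).
\]
A plus boundary condition on $B_r(x)$ adds a field of at most $\beta d$ on $B_r(x)\setminus B_{r-1}(x)$. It therefore raises $m^{(r)}$ by at most $(\beta d/h)(m^{(r)}-m^{(r-1)})$, which tends to zero. The two measures are stochastically ordered and have the same means, so they are equal.
\end{proof}

By the Edwards--Sokal coupling, the free and wired $q=2$ random-cluster measures on $R$ also coincide when $h>0$. We call this measure $\psi_R$.

\subsection{Coupling the random-cluster and Ising models}\label{sec:color}

Let $q>2$ and $h>0$. Give the vertices of $I$ the color $+$. Color each other cluster $+$, $-$ or $0$ with probabilities $1/q$, $1/q$ and $(q-2)/q$. To do so as a factor, take further uniform variables $\xi_{\infty,v}$, and let each cluster use the one at its \textbf{leader}, the vertex with the smallest label $L$. Let $\sigma_x\in\{1,-1,0\}$ be the color of $x$, and let $R=\{x:\sigma_x\ne0\}$ be the red set. The pair $(\omega,\sigma)$ is independent of $L$. The following is the infinite-volume form of an observation from \cite{BGJ}.

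\begin{lemma}\label{lem:color}
Given $R$, the restriction of $\omega$ to $R$ has law $\psi_R$, and $\sigma$ is the Ising configuration on $R$ associated to it by the Edwards--Sokal coupling.
\end{lemma}

\begin{proof}
Color $\omega^\Lambda$ by the same rule, obtaining $R^\Lambda$. Then $(\omega^\Lambda,R^\Lambda)\to(\omega,R)$ pointwise. A red cluster without an open site has weight $q\cdot(2/q)=2$. So given $R^\Lambda$, the configuration on $R^\Lambda$ is a wired $q=2$ model. If $B_r(o)\subset\Lambda$, its restriction to $R^\Lambda\cap B_r(o)$ lies stochastically between the free and wired measures of that set. Both bounds depend on $R^\Lambda$ only through $R^\Lambda\cap B_{r+1}(o)$, so they pass to the limit $\Lambda\uparrow V$. Now let $r\to\infty$ and use Lemma~\ref{lem:field}. Finally, given $(\omega,R)$, the red clusters outside $I$ carry independent fair signs.
\end{proof}

Let $\cC_x$ be the cluster of $x$. Let $D_x=\cC_x$ if $x\in R\setminus I$, and $D_x=\emptyset$ otherwise. Define
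\[
m_x=\E[\sigma_x\mid R],\quad \Gamma(x,y)=\Cov(\sigma_x,\sigma_y\mid R),\quad \chi_x=\sum_y\Gamma(x,y),\quad u_x=\E\big[|D_x|\bigm| R\big].
\]
We have $m_x=\P(x\in I\mid R)$ and
\begin{equation}\label{eq:ES}
\Gamma(x,y)=\P(y\in D_x\mid R)+\Cov(\1_{x\in I},\1_{y\in I}\mid R),
\end{equation}
where both terms are nonnegative. Thus $u_x\le\chi_x\le1/h$, and $m,\chi,u$ are bounded factors of i.i.d. Their means are
\begin{equation}\label{eq:means}
\theta=\E m_o=\theta_q(\beta,h),\qquad\bar\chi=\E\chi_o,\qquad\bar u=\E u_o=\tfrac2q\,\E\big[|\cC_o|;\,o\notin I\big].
\end{equation}

\section{Summing covariances}\label{sec:sum}

On an amenable graph, a summable covariance function has a nonnegative sum. On a nonamenable graph this can fail, even for a factor of i.i.d. We show that it holds for local functions of the colors, because the coding of $\omega$ is monotone.

Call $(\beta,h)\in(0,\infty)^2$ \textbf{regular} if $\sum_{t\in E\cup V}\Cov(\omega_s,\omega_t)<\infty$ for every $s\in E\cup V$. For each $q$, almost every pair is regular. Indeed, $\partial_\beta\phi_\Lambda(\omega_s)\ge\sum_{e\in E}\Cov_{\phi_\Lambda}(\omega_s,\omega_e)$, and all terms are nonnegative. By Fatou's lemma, $\int_0^\infty\sum_e\Cov(\omega_s,\omega_e)\,d\beta\le1$ for every $h$. The same argument in the variable $h$ handles the sites.

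\begin{lemma}\label{lem:psd}
Let $q>2$ and let $(\beta,h)$ be regular. Let $(F_x)$ be an equivariant function of $\sigma$ such that $F_x$ depends only on the colors in $B_r(x)$. Then $\sum_y\Cov(F_o,F_y)$ converges absolutely and is nonnegative.
\end{lemma}

\begin{proof}
Write $y\Leftrightarrow z$ if $y$ and $z$ are in the same cluster or both in $I$. Let $N_x$ be the number of events of the form $\{y\Leftrightarrow z\}$ or $\{y\in I\}$, with $y,z\in B_r(x)$, that occur. We first show that
\begin{equation}\label{eq:N}
\sum_y\Cov(N_o,N_y)<\infty .
\end{equation}
Fix $y,z\in B_r(x)$ and a path $\gamma$ joining them in $B_r(x)$. Let $O$ be the event that the edges of $\gamma$ are open. Let $\phi'$ have density proportional to $1+(q-1)\1_{y\Leftrightarrow z}$ with respect to $\phi$. This is the wired measure on the graph with $y$ and $z$ identified, so it is positively associated. Also $\phi'(\cdot\mid O)=\phi(\cdot\mid O)$. For bounded increasing $f$ we get
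\[
\tfrac12\Cov(\1_{y\Leftrightarrow z},f)\le\phi'(f)-\phi(f)\le\phi(f\mid O)-\phi(f)=\frac{\Cov(\1_O,f)}{\phi(O)}\le\sum_{s\in\gamma}\frac{\Cov(\omega_s,f)}{\phi(O)},
\]
where the last step holds because $\sum_{s\in\gamma}\omega_s-\1_O$ is increasing. The same argument applies to $\{y\in I\}$, with $\gamma$ replaced by the single site $y$. Applying these bounds first to $N_o$ and then to $N_y$ reduces \eqref{eq:N} to regularity.

Now condition on $L$, which does not change the law of $(\omega,\sigma)$. Order the indices $j=(k,s)$ of the variables $\xi_j$ lexicographically by $(k,L_s)$, so that the color variables come last. Assign each index to a vertex: to $s$ if $s\in V$, and to the endpoint of $s$ with the smaller label if $s\in E$. Let $\xi'$ be an independent copy of $\xi$. For bounded $f$, put $f_j(t)=\E[f\mid L,\xi_{<j},\xi_j=t]$ and
\[
\Delta_jf=2^{-1/2}\big(f_j(\xi_j\vee\xi_j')-f_j(\xi_j\wedge\xi_j')\big).
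\]
Then $\Delta_j$ is linear, and $\Delta_jf\ge0$ when $f$ is an increasing function of $\omega$. By \eqref{eq:hoeff}, $\Cov(F_x,F_y)=\E\sum_j\Delta_jF_x\,\Delta_jF_y$. Mass transport therefore gives
\begin{equation}\label{eq:gram}
\sum_y\Cov(F_o,F_y)=\E\sum_{j\text{ assigned to }o}\Big(\sum_x\Delta_jF_x\Big)^2\ge0,
\end{equation}
provided that the right-hand side remains finite when $\Delta_jF_x$ is replaced by $|\Delta_jF_x|$. For $N$ in place of $F$, the identity holds with no proviso, since all terms are nonnegative.

It remains to check the proviso. Let $M=2\|F_o\|_\infty$. The function $\bar F_x=\E[F_x\mid\omega]$ is determined by the events counted by $N_x$, so $MN_x\pm\bar F_x$ are both increasing. For $j=(k,s)$ with $k<\infty$, it follows that $|\Delta_jF_x|=|\Delta_j\bar F_x|\le M\Delta_jN_x$. These indices contribute a finite amount by \eqref{eq:N}. For $j=(\infty,o)$, $\Delta_jF_x$ vanishes unless $o$ leads a cluster outside $I$ that meets $B_r(x)$. This index contributes at most a constant times
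\[
\E\big[|\cC_o|^2;\,o\notin I,\ o\text{ is a leader}\big]=\E\big[|\cC_o|;\,o\notin I\big]=\tfrac q2\bar u<\infty .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:one}
If $q>2$ and $(\beta,h)$ is regular, then $\bar\chi\le\frac{2(q-1)}{q-2}\,\bar u$.
\end{prop}

\begin{proof}
Let $Y_x=\sigma_x-1$ for $x\in R$, and $Y_x=2/(q-2)$ for $x\notin R$. Then $Y_x-\sigma_x$ is a function of $R$. Given $\omega$, the process $Y$ vanishes on $I$. Its values on the other clusters are independent, with mean zero and variance $4(q-1)/(q(q-2))$. By \eqref{eq:means},
\[
\sum_y\E[Y_oY_y]=\frac{2(q-1)}{q-2}\,\bar u .
\]
Fix $r$. Let $M_x$ be the conditional mean of $\sigma_x$ given $R$ and the colors outside $B_r(x)$, and let $Z_x=\sigma_x-M_x$. By Lemma~\ref{lem:color}, $M_x$ depends only on the colors in $B_{r+1}(x)$, and for fixed $R$ it is increasing in $\sigma$. Conditional FKG gives $\E[Z_xM_y]\ge0$ and $\E[Z_x\sigma_y]\ge0$. Also $\E[Z_xY_y]=\E[Z_x\sigma_y]$, since $\E[Z_x\mid R]=0$. So $F=Y-Z$ satisfies
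\[
\Cov(F_o,F_y)=\E[Y_oY_y]-\E[\sigma_oZ_y]-\E[Z_oM_y]\le\E[Y_oY_y]-\E[\sigma_oZ_y].
\]
Lemma~\ref{lem:psd} yields $\sum_y\E[\sigma_oZ_y]\le\sum_y\E[Y_oY_y]$. The plus measure on $R$ is tail trivial, so $\E[\sigma_oZ_y]\to\E\,\Gamma(o,y)$ as $r\to\infty$. We conclude by Fatou's lemma.
\end{proof}

\section{A gap in the percolation probability}\label{sec:gap}

We call $\beta_1>0$ \textbf{dispersive} if there are kernels $K_0$ and $K$ with $\|K\|_1\|K\|\le\frac18$ such that
\begin{equation}\label{eq:disp}
\Gamma_H\le K_0+K\Gamma_H\qquad\text{for all finite }H\subset V,\ \beta\le\beta_1\text{ and }h\ge0 .
\end{equation}
This is a property of the Ising model alone. Taking $h=0$ and using $\|K\|\le\frac12$, we see that it implies $\|S_H\|\le2\|K_0\|$. Hence $S:=S_{\beta_1}$ is bounded on $\ell^2(V)$.

\begin{thm}\label{thm:gap}
Let $\beta_1$ be dispersive and let $Q>2$. There is $c>0$ such that, for all $q\in(2,Q]$ and $\beta<\beta_1$, either $\theta_q(\beta)=0$ or $\theta_q(\beta)\ge c(q-2)^2$.
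\end{thm}

Comparison with Bernoulli percolation shows that $\theta_q(\beta)=0$ for $\beta<1/(2d)$. Until the proof of the theorem we therefore assume that
\[
2<q\le Q,\qquad 1/(2d)\le\beta\le\beta_1,\qquad0<h\le1,\qquad\theta\le\tfrac12 .
\]
The positive constants $c$ and $C$ depend only on $G$, $Q$, $\beta_1$, $K_0$ and $K$. By \eqref{eq:means} we have $\bar\chi\ge\bar u\ge1/Q$. Since $m_x\ge\tanh h$ on $R$, we also have $h\le C\theta$.

\subsection{Moment bounds}

\begin{lemma}\label{lem:mom}
We have $\|m_o\|_{L^4}\le C\theta$, $\ \|\chi_o\|_{L^4}\le C\bar\chi$ and $\|u_o\|_{L^4}\le C\bar u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spec} and the bounds just stated, it suffices to prove, with $b=\|K_0\|_1$, that
\[
\chi\le b+K\chi,\qquad m\le hb+Km,\qquad u\le b+Ku .
\]
For the first, let $H\uparrow R$ in \eqref{eq:disp} and take row sums. For the second, take row sums in \eqref{eq:disp}, integrate the field from $0$ to $h$, and let $H\uparrow R$.

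For the third, consider a wired finite-volume approximation of $\psi_R$. Given $I$, the rest of the configuration is a free zero-field $q=2$ model on the finite set $H=R\setminus I$. So the probability $\tau(x,y)$ that $y\in D_x$ is an average of the matrices $S_H$, and $\tau\le K_0+K\tau$. Pass to the limit and take row sums.
\end{proof}

\subsection{Pivotal edges}

Let $\cN=\sum_{y\sim o}\E[|\cC_o|;\,o\notin I,\ y\in I]$. The next lemma adapts the revealment inequality of O'Donnell and Servedio~\cite{OS} to infinite volume.

\begin{lemma}\label{lem:explore}
We have $\bar\chi\ge c\,\cN^2/\theta$.
\end{lemma}

\begin{proof}
Given $\sigma$, the restriction of $\omega$ to the plus vertices is an independent percolation. Its edges are open with probability $p=1-e^{-2\beta}$ and its sites with probability $1-e^{-2h}$. Almost surely, $I$ is the set of vertices joined to an open site in this percolation. In particular $\P(a\in I\mid\sigma)$ is increasing in $\sigma$. By \eqref{eq:ES} and FKG given $R$,
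\[
\E\,\Gamma(a,b)\ge\E\Cov(\1_{a\in I},\1_{b\in I}\mid\sigma).
\]

Condition on $\sigma$ and on fresh i.i.d.\ labels that order the edges. Explore the percolation in rounds. Round $0$ reveals all sites. Round $n\ge1$ reveals the set $E_n$ of unrevealed edges having an endpoint already known to be joined to an open site. Let $\cF_n$ be the information after round $n$. Each event $\{a\in I\}$ is determined by $\bigvee_n\cF_n$.

For $e\in E_n$, let $X_e(a)$ be the conditional probability that $e$ is pivotal for $\{a\in I\}$, given $\cF_{n-1}$ and the states of the earlier edges of $E_n$. Set $X_e(a)=0$ if $e$ is never revealed. Decompose the covariance along $(\cF_n)$. Round $0$ contributes a nonnegative amount by Harris' inequality. Applying \eqref{eq:hoeff} within each later round, we get
\[
\E\,\Gamma(a,b)\ge p(1-p)\sum_e\E[X_e(a)X_e(b)].
\]
Put $X_e=\sum_aX_e(a)$. This vanishes unless $e$ meets $I$, which has probability at most $2\theta$. By mass transport and Cauchy--Schwarz,
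\[
\bar\chi\ge\frac{p(1-p)}2\sum_{e\ni o}\E X_e^2\ge\frac{p(1-p)}{4d\theta}\Big(\sum_{e\ni o}\E X_e\Big)^2 .
\]
Every pivotal edge is eventually revealed, so $\E X_e$ is the expected number of vertices for which $e$ is pivotal. If $o\notin I$, $y\in I$ and $\cC_o$ is colored $+$, then the edge $oy$ is pivotal for all of $\cC_o$. Thus $\sum_{e\ni o}\E X_e\ge\cN/q$.
\end{proof}

\begin{lemma}\label{lem:touch}
We have $\cN\ge c\,\theta\,\bar u$.
\end{lemma}

\begin{proof}
Let $\tilde m_z=\sum_{v\in B_1(z)}m_v$. We claim that for finite $D\subset R$ and every $y$,
\begin{equation}\label{eq:delete}
m_y^{R\setminus D}\ge m_y-C\sum_{z\in D}S(y,z)\,\tilde m_z .
\end{equation}
This is clear if $y\notin R\setminus D$. Otherwise, work in finite volume and multiply the couplings between $D$ and its complement by $t\in[0,1]$. By the GHS and Griffiths inequalities, the derivative in $t$ of the magnetization at $y$ is at most
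\[
\beta\sum_{z\in D}\sum_{v\sim z}\big(S(y,v)m_z+S(y,z)m_v\big).
\]
Griffiths' inequality also gives $S(y,v)\tanh\beta_1\le S(y,z)$, and \eqref{eq:delete} follows.

Given $R$ and $D_o=D\neq\emptyset$, the configuration on $R\setminus D$ has law $\psi_{R\setminus D}$. Hence, for $k\ge1$,
\[
\cN_k:=\sum_yP^k(o,y)\,\E\big[|D_o|;\,y\in I\big]\ \ge\ \E\big[u_o\,(P^km)_o\big]-C\,\E\Big[|D_o|\sum_{z\in D_o}(P^kS)(o,z)\,\tilde m_z\Big].
\]
By Lemmas~\ref{lem:spec} and~\ref{lem:mom}, the first term on the right is at least $(1-C\rho^k)\theta\bar u$. By mass transport, the last expectation equals $\E\langle\1_{D_o},P^kS(\tilde m\1_{D_o})\rangle$, which is at most
\[
\rho^k\|S\|\,\big(\E|D_o|\big)^{1/2}\Big(\E\sum_{z\in D_o}\tilde m_z^2\Big)^{1/2}=\rho^k\|S\|\,\bar u^{1/2}\,\E[u_o\tilde m_o^2]^{1/2}\le C\rho^k\theta\bar u .
\]
Here we used mass transport and Lemma~\ref{lem:mom} again. We can thus fix $k\le C$ with $\cN_k\ge\frac12\theta\bar u$.

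Finally, suppose that $o\notin I$ and $y\in I$, and open the edges of a walk of length $k$ from $o$ to $y$ one at a time. Just before $o$ joins $I$, the next edge links $I$ to a cluster outside $I$ that contains the original cluster of $o$. Insertion tolerance now gives $\cN_k\le kC^k\cN$.
\end{proof}

\subsection{A lower bound on the susceptibility}

The following is an inhomogeneous form of the Aizenman--Barsky--Fern\'andez inequality~\cite{ABF}. We derive it using the random set from \cite{DT}.

\begin{lemma}\label{lem:abf}
We have $\theta\le C(h+\theta^3)\,\bar\chi$.
\end{lemma}

\begin{proof}
Work on $H=R\cap B_n(o)$ with a ghost vertex $g$, and assume $o\in R$. Under the probability measure $\W^\emptyset$, let $U$ be the set of vertices not connected to $g$. By \eqref{eq:switch}, $o\in U$ with probability $1-(m^H_o)^2$. On this event, the modified Simon inequality with $z=g$ reads
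\[
m^H_o\le\sum_{x\in U}S_U(o,x)\Big(h+\beta\sum_{y\sim x,\ y\in H\setminus U}m^H_y\Big).
\]
Given $U$, the first current is an unconstrained sourceless zero-field current on $U$. Multiplying by $S_U(o,x)$ therefore changes its sources to $o$ and $x$. By \eqref{eq:switch},
\[
\W^\emptyset[S_U(o,x)]=\W^{ox}[o\nlr g]=\Gamma_H(o,x).
\]
In the same way,
\[
\W^\emptyset[S_U(o,x)\1_{y\notin U}]=\W^{ox}[o\nlr g,\ y\lr g]\le\Gamma_H(o,x)\,(m^H_y)^2 .
\]
For the last step, condition on the cluster of $o$. Both currents are sourceless outside it, so \eqref{eq:switch} and Griffiths' inequality bound the conditional probability of $y\lr g$ by $(m^H_y)^2$.

Average over $U$ and let $n\to\infty$, using the uniform convergence in Lemma~\ref{lem:field}. This gives
\[
m_o\le m_o^3+h\chi_o+\beta\sum_x\Gamma(o,x)\sum_{y\sim x}m_y^3 .
\]
By mass transport, the last term has mean $\beta\,\E[\chi_o\sum_{y\sim o}m_y^3]$. H\"older's inequality and Lemma~\ref{lem:mom} bound this by $C\bar\chi\theta^3$. Also $\E m_o^3\le C\theta^3\le C\bar\chi\theta^3$.
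\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $(\beta,h)$ be regular and satisfy the standing assumptions. Lemmas~\ref{lem:explore} and~\ref{lem:touch} and Proposition~\ref{prop:one} give
\[
\bar\chi\ge c\,\theta\,\bar u^2\ge c\,(q-2)^2\,\theta\,\bar\chi^2 .
\]
As $0<\bar\chi<\infty$, it follows that $(q-2)^2\theta\bar\chi\le C$. By Lemma~\ref{lem:abf},
\begin{equation}\label{eq:final}
(q-2)^2\,\theta_q(\beta,h)^2\le C\big(h+\theta_q(\beta,h)^3\big).
\end{equation}
Now let $\beta<\beta_1$ with $0<\theta_q(\beta)<\frac12$. Choose regular pairs decreasing to $(\beta,0)$. By right-continuity, \eqref{eq:final} holds with $h=0$, so $\theta_q(\beta)\ge(q-2)^2/C$.
\end{proof}

\section{The Ising model just beyond its critical point}\label{sec:ising}

In this section $\beta_c=\beta_c(2)$. It is positive, and it is finite by Lemma~\ref{lem:peierls} below.

\begin{prop}\label{prop:disp}
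Some $\beta_1>\beta_c$ is dispersive.
\end{prop}

We show that, as $\beta\uparrow\beta_c$, the row sum of $S_\beta$ is $O(1/(\beta_c-\beta))$ and its $\ell^2$ norm is of smaller order. This two-step plan comes from Hutchcroft's work on percolation on hyperbolic graphs~\cite{HutHyp}. For Bernoulli percolation, $\ell^2$ boundedness beyond the critical point was recently proved on all nonamenable quasi-transitive graphs~\cite{OAI}. The short paths counted in Lemma~\ref{lem:l2} are similar in spirit to the pivotal corridors of that paper.

\subsection{The two-point function}

In this subsection $h=0$. For finite $H$, \eqref{eq:switch} gives
\begin{equation}\label{eq:wr}
S_H(a,x)S_H(y,b)-S_H(a,y)S_H(x,b)\ \le\ \W^{axyb}[a\lr x,\ a\nlr y]\ \le\ S_H(a,x)S_H(y,b).
\end{equation}
The middle term is at most $\W^{axyb}[x\nlr y]=\Cov(\sigma_a\sigma_b,\sigma_x\sigma_y)$. By symmetry in $x$ and $y$, this covariance is at least the absolute value of the left-hand side of \eqref{eq:wr}. This is an inequality of Ginibre~\cite{Gin}.

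\begin{lemma}\label{lem:l1}
For $\beta<\beta_c$ we have $\|S_\beta\|_1\le1/(\iota(\beta_c-\beta))$.
\end{lemma}

\begin{proof}
Write $s(\beta)=\|S_\beta\|_1$. We have $\partial_\beta S_H(o,b)=\sum_{xy\in E(H)}\Cov(\sigma_o\sigma_b,\sigma_x\sigma_y)$. Apply Ginibre's inequality, integrate, let $H\uparrow V$ using Fatou's lemma, and sum over $b$. For $\beta<\beta'<\beta_c$ this gives
\[
s(\beta')-s(\beta)\ge\int_\beta^{\beta'}s(t)\sum_{xy\in E}|S_t(o,x)-S_t(o,y)|\,dt\ge\iota\int_\beta^{\beta'}s(t)^2\,dt .
\]
The last step applies the isoperimetric inequality to the level sets of $S_t(o,\cdot)$. So the positive decreasing function $1/s$ has derivative at most $-\iota$ almost everywhere on $(0,\beta_c)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:l2}
We have $(\beta_c-\beta)\|S_\beta\|\to0$ as $\beta\uparrow\beta_c$.
\end{lemma}

\begin{proof}
Let $\beta_c/2\le\beta<\beta_c$ and $s=\|S_\beta\|_1$. If $s$ stays bounded there is nothing to prove. So assume $s\to\infty$. By Lemma~\ref{lem:l1} it suffices to show that $\|S_\beta\|/s\to0$.

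Fix $k\ge1$ and a finite set $U$, and put $J(x,y)=\1_U(x)P^k(x,y)$. For $x\ne y$ with $J(x,y)>0$, choose a geodesic $\zeta=\zeta_{xy}$ from $x$ to $y$, viewed also as a current with values in $\{0,1\}$. Let $H$ be a finite set containing these paths and two vertices $a,b$. Under $\W^{ab}$, define
\[
X_{xy}=\prod_{e\in\zeta}\frac{n_1(e)}\beta\cdot\1\{a\lr x\text{ and }a\nlr y\text{ in }n_1+n_2-\zeta\},\qquad X=\sum_{x\ne y}J(x,y)X_{xy}.
\]
By parity, if $X_{xy}\ne0$ then $a\nlr b$ and $y\lr b$ in $n_1+n_2-\zeta$. Since $w(n_1)\prod_{e\in\zeta}(n_1(e)/\beta)=w(n_1-\zeta)$, we have
\begin{equation}\label{eq:first}
\W^{ab}[X_{xy}]=\W^{axyb}[a\lr x,\ a\nlr y].
\end{equation}
We claim that, with $C_k$ depending only on $k$ and $G$,
\begin{equation}\label{eq:second}
\W^{ab}[X^2]\le2\,(S_HJS_HJS_H)(a,b)+C_k\,(S_HJS_H)(a,b).
\end{equation}

Suppose first that $\zeta=\zeta_{xy}$ and $\zeta'=\zeta_{x'y'}$ are vertex-disjoint and $X_{xy}X_{x'y'}\ne0$. Consider the clusters of $a$ and $b$ in $n'=n_1+n_2-\zeta-\zeta'$. They are joined in $n_1+n_2$, but not in $n'+\zeta$ or in $n'+\zeta'$. So one of them meets only $\zeta$ and the other meets only $\zeta'$. Say the cluster of $a$ meets $\zeta$. It is then unchanged by adding $\zeta'$, so it contains $x$ and none of $y,x',y'$. Likewise the cluster of $b$ contains $y'$ and none of $x,y,x'$.

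Change variables to $n_1-\zeta-\zeta'$ and condition on these two clusters. Outside them the sources are $y$ and $x'$. By Griffiths' inequality, removing these two sources costs a factor of at most $S_H(y,x')$. What remains is at most $\W^{axy'b}[a\lr x]=S_H(a,x)S_H(y',b)$. Together with the symmetric case, this gives the first term in \eqref{eq:second}.

Each chosen path meets at most $C_k$ others. So the intersecting pairs contribute at most $C_k\sum_{x\neq y}J(x,y)\W^{ab}[X_{xy}^2]$. Changing variables as in \eqref{eq:first},
\[
\W^{ab}[X_{xy}^2]=\W^{axyb}\Big[\prod_{e\in\zeta}\frac{n_1(e)+1}\beta\,\1\{a\lr x,\ a\nlr y\}\Big].
\]
Given which values of $n_1$ are zero, odd, or positive and even, these values are independent with means at most $2+\beta$. The last display is therefore at most $C_kS_H(a,x)S_H(y,b)$, by \eqref{eq:wr}. This proves \eqref{eq:second}.

For $\lambda>0$ we have $S_H(a,b)=\W^{ab}[1]\ge\W^{ab}[2\lambda X-\lambda^2X^2]$. Insert \eqref{eq:wr}, \eqref{eq:first} and \eqref{eq:second}, noting that the left-hand side of \eqref{eq:wr} vanishes for $x=y$. Let $H\uparrow V$, sum over $a\in U$ and $b\in V$, and divide by $s$. With $f=S_\beta\1_U$, we get
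\[
|U|\ge2\lambda\langle\1_U,f-P^kf\rangle-2\lambda^2\langle f\1_U,P^kf\rangle-C_k\lambda^2\langle\1_U,f\rangle .
\]
Now $0\le f\le s$ and $\|P^kf\|_{\ell^2}\le\rho^ks|U|^{1/2}$. Taking $\lambda=t/s$ gives
\[
\frac{\langle\1_U,S_\beta\1_U\rangle}{s|U|}\le\alpha:=\frac1{2t}+(1+t)\rho^k+\frac{C_kt}{2s}
\]
for every finite $U$. Cheeger's inequality \cite[Theorem 6.7]{LP}, applied to the symmetric Markov kernel $S_\beta/s$, yields $\|S_\beta\|/s\le\sqrt{2\alpha}$. Let $\beta\uparrow\beta_c$, then $k\to\infty$, and then $t\to\infty$.
\end{proof}

\subsection{Changing the temperature}

We combine a Gaussian decomposition of the measure with the Ding--Song--Sun inequality, as was done for a different purpose in \cite{BD}.

\begin{lemma}\label{lem:temp}
Let $\beta=\beta_0+\delta$ with $\beta_0\ge0$ and $\delta>0$. For all finite $H$ and $h\ge0$,
\[
\Gamma_H\le S_{\beta_0}+\delta\,S_{\beta_0}(A+d\,\mathrm{Id})\,\Gamma_H .
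\]
\end{lemma}

\begin{proof}
For each edge $e=uv$ of $H$, let $\eta_e=\sigma_u+\sigma_v+\delta^{-1/2}g_e$, where the $g_e$ are independent standard Gaussians. Given $\eta$, the spins form an Ising model at inverse temperature $\beta_0$ with fields $h+\delta\sum_{e\ni v}\eta_e$. By the Ding--Song--Sun inequality, $\Cov(\sigma_x,\sigma_y\mid\eta)\le S_{\beta_0}(x,y)$. Hence $\Phi(\eta)=\E[\sigma_x\mid\eta]$ satisfies
\[
\partial\Phi/\partial\eta_e\le\ell_e:=\delta\big(S_{\beta_0}(x,u)+S_{\beta_0}(x,v)\big).
\]
So $\sum_e\ell_e\eta_e-\Phi(\eta)$ is increasing in $\eta$, and its conditional mean given $\sigma$ is increasing in $\sigma$. By FKG,
\[
\Cov(\Phi(\eta),\sigma_y)\le\sum_{e=uv}\ell_e\big(\Gamma_H(u,y)+\Gamma_H(v,y)\big)\le\delta\,\big(S_{\beta_0}(A+d\,\mathrm{Id})\Gamma_H\big)(x,y).
\]
It remains to note that $\Gamma_H(x,y)=\E\Cov(\sigma_x,\sigma_y\mid\eta)+\Cov(\Phi(\eta),\sigma_y)$.
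\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disp}]
Let $\beta_0=\beta_c-\varepsilon$ and $\beta_1=\beta_c+\varepsilon$. Take $K_0=S_{\beta_0}$ and $K=2\varepsilon S_{\beta_0}(A+d\,\mathrm{Id})$. Then \eqref{eq:disp} holds by Lemma~\ref{lem:temp} for $\beta_0<\beta\le\beta_1$, and for $\beta\le\beta_0$ we simply have $\Gamma_H\le K_0$. Lemma~\ref{lem:l1} gives $\|K\|_1\le4d/\iota$, and Lemma~\ref{lem:l2} gives $\|K\|\to0$ as $\varepsilon\to0$.
\end{proof}

\section{Discontinuity of the phase transition}\label{sec:proofs}

We begin with a standard Peierls estimate.

\begin{lemma}\label{lem:peierls}
For $q\ge2$ we have $2\iota\,\beta_c(q)\le\log(4edq)$.
\end{lemma}

\begin{proof}
Let $h=0$, and color $\omega^\Lambda$ as in Section~\ref{sec:color}. The probability that the set of non-plus vertices equals $D$ is proportional to
\[
e^{-2\beta\#\{\text{edges meeting }D\}}\sum_{\omega\subset E(D)}(e^{2\beta}-1)^{|\omega|}(q-1)^{\#\{\text{clusters of }(D,\omega)\}} .
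\]
This weight factorizes over the components of $D$. The factor of a component $U$ is at most $(qe^{-2\beta\iota})^{|U|}$, which therefore bounds the probability that $U$ is a component. At most $(ed)^n$ connected sets of size $n$ contain $o$. So if $e^{2\beta\iota}\ge4edq$, then $o$ is non-plus with probability at most $\sum_{n\geq1}4^{-n}=\frac13$. In the limit, $(1-\theta_q(\beta))(1-1/q)\le\frac13$, and so $\theta_q(\beta)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta_1>\beta_c(2)$ be given by Proposition~\ref{prop:disp}. By the comparison inequalities \cite[Theorem 3.21]{Gri},
\[
e^{2\beta_c(q)}-1\le\frac q2\big(e^{2\beta_c(2)}-1\big)\qquad(q\ge2).
\]
Hence there is $q_0>2$ such that $\beta_c(q)<\beta_1$ for $2<q<q_0$. Theorem~\ref{thm:gap} gives $\theta_q(\beta)\ge c(q-2)^2$ for $\beta_c(q)<\beta<\beta_1$. Let $\beta\downarrow\beta_c(q)$ and use right-continuity.
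\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allq}]
We have $d\ge3$, so $\rho\le\frac1{16}$ and $\iota\ge d/2$. Let $\beta_1=d^{-1}\log(30dq)$. By Lemma~\ref{lem:peierls}, $\beta_c(q)<\beta_1$. As before, it suffices to show that the nonzero values of $\theta=\theta_q(\beta)$ for $\beta<\beta_1$ are bounded below.

\paragraph{Case $q\le30d^2$.}
In the Ising model, the conditional mean of $\sigma_x$ given the other spins is $\tanh(h+\beta\sum_{y\sim x}\sigma_y)$. Subtracting it from $\beta\sum_{y\sim x}\sigma_y$ leaves an increasing function. By FKG, \eqref{eq:disp} holds with $K_0=\mathrm{Id}$ and $K=\beta_1A$. Since $\beta_1d\le\log(900d^3)\le10\log d$, we have $\|K\|_1\|K\|=(\beta_1d)^2\rho\le\frac18$. So Theorem~\ref{thm:gap} applies.

\paragraph{Case $q>30d^2$.}
Let $N$ be the number of neighbors of $o$ in $I$. Under $\phi_\Lambda$, call a neighbor of $o$ useful if it is joined to the boundary by an open path avoiding $o$. Condition on all edges except those from $o$ to useful neighbors. If there are $n$ useful neighbors, then $o$ is joined to the boundary with conditional probability $(e^{2\beta n}-1)/(e^{2\beta n}-1+q)$. Letting $\Lambda\uparrow V$, we get
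\[
\theta\le\E\min\{1,(e^{2\beta N}-1)/q\}.
\]
If $N\le d/8$, then $e^{2\beta N}\le(30dq)^{1/4}\le\sqrt q$. Also $\P(N\ge1)\le d\theta$, and Lemma~\ref{lem:spec} gives $\E(N/d)^2\le\theta^2+\rho^2\theta$. Therefore
\[
\theta\le\frac{d\theta}{\sqrt q}+64(\theta^2+\rho^2\theta)\le\frac34\theta+64\theta^2 .
\]
So either $\theta=0$ or $\theta\ge1/256$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
We need generating sets with $\rho\log^2d\to0$. Their existence is due to Thom~\cite{Thom}, and we recall the idea. Let $\mu$ be uniform on a finite symmetric generating set $\Sigma$, with convolution norm $\rho_0<1$. The nonzero values of $\mu^{*k}$ lie in $[|\Sigma|^{-k},1]$. So one of its dyadic level sets $T$ has mass at least $c/k$. This set is symmetric, and the uniform measure on it is at most $Ck\mu^{*k}$. Its convolution norm is thus at most $Ck\rho_0^k$. That norm is also at least $1/|T|$. Hence the generating set $(T\cup\Sigma)\setminus\{1\}$ has spectral radius $O(k\rho_0^k)$, while the logarithm of its size is $O(k)$. Apply Theorem~\ref{thm:allq} with $k$ large.
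\end{proof}

\section{Perspectives and open questions}\label{sec:open}

Proposition~\ref{prop:one} holds for all $q>2$. The restriction on $q$ in Theorem~\ref{thm:main} arises because we bound the Ising model on $R$ by the Ising model on all of $G$. For larger $q$ the latter may be deep in its ordered phase.

\begin{question}
Is the transition discontinuous for all $q>2$ on every nonamenable unimodular transitive graph? It would suffice to prove Lemmas~\ref{lem:mom} and~\ref{lem:touch} whenever $\theta$ is small, without assuming dispersivity.
\end{question}

On a regular tree the jump is of order $q-2$ as $q\downarrow2$, and the wired critical point is strictly smaller than the free one.

\begin{question}
Do these two statements hold on every nonamenable unimodular transitive graph, at least for $q$ slightly larger than $2$?
\end{question}

Finally, we used mass transport throughout Sections~\ref{sec:sum} and~\ref{sec:gap}, so the nonunimodular case remains open.

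\end{document}
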